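\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sU}{\mathsf U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
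\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\begin{document}
\title{Long time behavior for resistive plasma in a tokamak:\\ justification of the Grad--Hogan model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a compressible plasma in an axisymmetric torus on the resistive time scale. We prove that the Grad--Hogan model, in which the plasma diffuses through a family of equilibria, is locally well posed for smooth stable data with nested magnetic surfaces. We also prove that it is the vanishing resistivity limit of weak solutions of magnetohydrodynamics. No smallness is required on the pressure, the inverse aspect ratio or the shaping. The limit velocity is a Lagrange multiplier. It is eliminated by averaging for the existence theory, and used as a test function for the convergence.
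\end{abstract}

\paragraph{Keywords:} Long time behavior, Resistive magnetohydrodynamics, Grad--Hogan model, Modulated energy.

\paragraph{AMS classification:} 76W05, 35B25, 35K55, 82D10.

\section{Introduction}

In a tokamak, a hot plasma is held by a magnetic field whose lines wind on nested toroidal surfaces. The balance between the pressure and the Lorentz force is governed by the Alfv\'en time. The resistivity $\eps$ acts on a time which is longer by the factor $1/\eps$, of order $10^8$ in large devices. This second scale is that of a discharge, and it is very expensive to reach by a direct simulation of magnetohydrodynamics (MHD).

In 1970, Grad and Hogan \cite{GH} proposed to neglect the inertia on this scale. The plasma is then in equilibrium at each time, and its velocity adjusts itself in order to keep it so. After averaging over the magnetic surfaces, one finds diffusion equations for the profiles, coupled to the Grad--Shafranov equation for the shape of the surfaces \cite{GHS,HJ}. They contain the skin effect, the classical diffusion and the Pfirsch--Schl\"uter diffusion \cite{PS}. This reduction is the basis of the so-called $1\frac12$-dimensional transport codes \cite{Blum,Jardin}.

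The rigorous results concern mainly the static part of the problem. Equilibria with prescribed invariants solve Grad's nonlocal ``queer'' equations, for which we refer to \cite{MT,LS}. For the analogous question on steady Euler flows, Choffrut and \v Sver\'ak \cite{CS} treat an annulus by the Nash--Moser theorem, and they point out that an elliptic point requires a refinement of their method. Recent equilibria without the classical symmetries are found in \cite{GLT}, and relaxation without resistivity is studied in \cite{BFV}. Global weak solutions of compressible MHD are known for fixed $\eps$ \cite{DF,HW}. However, the usual relative energy estimate \cite{FJN} involves a factor $e^{C/\eps}$ on the resistive scale. Outside the one-dimensional geometries, we know of no proof that the Grad--Hogan evolution is well posed, nor that it describes the solutions of MHD.

The aim of this paper is to prove both facts for the axisymmetric compressible model in a torus, magnetic axis included. Our starting point is the work of Bostan and Vu \cite{BV} on the strongly magnetized Vlasov--Poisson--Fokker--Planck system. Their limit is also a constrained equation, whose multiplier is eliminated by averaging along the magnetic lines. Their key idea is to keep this multiplier in the convergence proof. Tested against the approximate constraint satisfied at fixed $\eps$, it cancels the first order terms in the balance of the modulated energy, and only a quadratic stress is left. Here the multiplier is the limit velocity, and the approximate constraint is the momentum equation.

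Two more ingredients are needed. First, an equilibrium is not a critical point of the energy. We subtract a time dependent Casimir functional, as in the energy--Casimir method \cite{Arnold,HMRW}, and we use finitely many other Casimirs to remove the remaining negative directions, in the spirit of \cite{WG}. Functionals of Arnold type have been applied to slowly diffusing concentrated vortices in \cite{GS,DG}. Second, regular limit solutions have to be constructed. The shape of the surfaces enters the diffusion equations at the highest order, and flux coordinates lose one derivative at the axis. We write the model as a fully nonlinear parabolic equation, in spaces which absorb this loss.

\section{Setting of the problem and main results}

\subsection{The physical model and scaling}

Let $(R,\varphi,Z)$ be cylindrical coordinates. Let $D$ be a smooth, bounded, simply connected domain of the $(R,Z)$ plane with $\overline D\subset\{R>0\}$. The plasma fills the solid torus generated by $D$, with outer normal $n$. All the fields are axisymmetric, and $\int f$ stands for $\int_Df\,R\,\mathrm dR\,\mathrm dZ$.

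We start from barotropic MHD in Alfv\'en units, with time $\tau$, resistivity $\eps$ and viscosity $\nu$. We set $t=\eps\tau$ and $\mu=\eps\nu$, and we write the velocity as $\eps w$. The density $\rho$, the scaled velocity $w$ and the magnetic field $B$ satisfy
\begin{gather}
\partial_t\rho+\Div(\rho w)=0,\label{mass}\\
\eps^2\big(\partial_t(\rho w)+\Div(\rho w\otimes w)\big)+\nabla p(\rho)=J\times B+\mu\Div S(w),\label{mom}\\
\partial_tB=\curl(w\times B-J),\qquad J=\curl B,\qquad \Div B=0.\label{ind}
\end{gather}
Here $S(w)=\nabla w+{}^t\nabla w+\lambda(\Div w)\mathrm{Id}$, with a fixed $\lambda\ge-2/3$. The wall is perfectly conducting and the fluid slips on it:
\[
w\cdot n=0,\qquad (S(w)n)\times n=0,\qquad B\cdot n=0,\qquad J\times n=0 .
\]
We assume that $p\in C^1([0,\infty))\cap C^\infty((0,\infty))$, that $p(0)=0$, that $p'>0$ on $(0,\infty)$, and that $s^{1-\gamma}p'(s)$ has a positive limit at infinity for some $\gamma\ge2$. The last condition only concerns large densities. The law may be isothermal, or adiabatic with exponent $5/3$, on the range of the limit density. We set $H(s)=s\int_1^sp(z)z^{-2}\mathrm dz$, so that $H''=p'/s$.

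With the notation $e=\nabla\varphi$, the field and the current are
\[
B=\nabla\psi\times e+Ie,\quad \psi|_{\partial D}=0,\qquad J=\nabla I\times e+je,\quad j=-R^2\Div(R^{-2}\nabla\psi).
\]
We call $U=(\rho,\psi,I)$ a state. Its energy is $\cE[U]=\int H(\rho)+\frac12|B|^2$. For a pair $f=(f_1,f_2)$ of functions of one variable, we introduce the Casimir functional and the associated current
\[
\cC_f[U]=\int\rho f_1(\psi)+R^{-2}If_2(\psi),\qquad \cJ_f[U]=\rho f_1'(\psi)R^2e+f_2'(\psi)B .
\]
For a function or a functional $G$, we write $G[\tilde U|U]=G[\tilde U]-G[U]-\mathrm dG[U](\tilde U-U)$.

\subsection{Main results}

The Grad--Hogan model consists of \eqref{mass}, \eqref{ind} and the constraint $\nabla p(\rho)=J\times B$. As recalled in Section \ref{Formal}, the constraint is solved by profiles $k=(h,g)$ such that
\begin{equation}\label{GS}
H'(\rho)=h(\psi),\qquad I=g(\psi),\qquad j=R^2\rho\,h'(\psi)+I\,g'(\psi).
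\end{equation}
A solution of \eqref{GS} with $\rho>0$ is called an \emph{equilibrium}. It is \emph{nested} if $\psi$ has only one critical point in $\overline D$, and this point is a nondegenerate interior maximum. We denote by $\mathsf p$ the pressure profile, so that $\mathsf p'=\rho h'$, and we set $\mathsf V=R^2\mathsf p''(\psi)+(gg')'(\psi)$.

An equilibrium is a critical point of $\cE-\cC_k$. The second variation in the direction $\dot U=(\varrho,\phi,\iota)\in L^2\times H^1_0\times L^2$ is
\begin{equation}\label{Q}
\mathcal Q(\dot U)=\int\frac{(H''(\rho)\varrho-h'\phi)^2}{H''(\rho)}+\frac{(\iota-g'\phi)^2+|\nabla\phi|^2-\mathsf V\phi^2}{R^2}.
\end{equation}

\begin{defi}
An equilibrium is stable if $\mathcal Q(\dot U)>0$ for all $\dot U\ne0$ such that $\mathrm d\cC_f[U]\dot U=0$ for every smooth $f$.
\end{defi}

This is the strict energy principle of ideal MHD \cite{BFKK} for axisymmetric perturbations, in its energy--Casimir form.

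\begin{defi}\label{Reg}
A regular solution of the Grad--Hogan model on $[0,T]$ is a pair $(U,w)$ with the following properties.

(i) The functions $\rho>0$, $\psi$, $\nabla\psi$, $I$ are Lipschitz on $[0,T]\times\overline D$. The field $w$ is bounded, belongs to $L^2(0,T;H^1)$ and is tangent to the wall.

(ii) Equations \eqref{mass} and \eqref{ind} hold in the sense of \eqref{W1} and \eqref{W3} below.

(iii) Each $U(t)$ is an equilibrium, with profiles $k(t,\cdot)$ defined on $\R$, and for some $\ell\in L^1(0,T)$, $\ell\ge1$,
\[
\|k(t)\|_{W^{3,\infty}}+\|\partial_tk(t)\|_{W^{2,\infty}}+\|\nabla w(t)\|_{L^\infty}+\|\partial_tw(t)\|_{L^\infty}\le\ell(t).
\]
\end{defi}

By (iii), the functions $k,k',k''$ are bounded and uniformly continuous on $[0,T]\times\R$. The distance between a solution $(U^\eps,w^\eps)$ of \eqref{mass}--\eqref{ind} and the limit is measured by
\[
\cK(t)=\frac{\eps^2}2\int\rho^\eps|w^\eps|^2,\qquad \cD(t)=\cE[U^\eps|U]=\int H[\rho^\eps|\rho]+\frac12|B^\eps-B|^2 .
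\]

\begin{thm}\label{ThmConv}
Let $(U,w)$ be a regular solution of the Grad--Hogan model on $[0,T]$, which is stable at each time. There are constants $\delta,C>0$ with the following property. If $\eps,\mu\ge0$ and $(U^\eps,w^\eps)$ is any weak solution in the sense of Definition \ref{Weak} with $\cK(0)+\cD(0)+\eps^2+\mu\le\delta$, then
\[
\operatorname*{ess\,sup}_{0<t<T}\,(\cK+\cD)(t)+\int_0^T\|J^\eps-J\|_{L^2}^2\,\mathrm dt\le C\big(\cK(0)+\cD(0)+\eps^2+\mu\big).
\]
\end{thm}

\begin{thm}\label{ThmEx}
Let $U_0$ be a nested stable equilibrium, of class $C^\infty$ together with its profiles, such that $J_0\times n=0$ on the wall. There are $T>0$ and a regular solution $(U,w)$ on $[0,T]$ with $U(0)=U_0$, which is nested and stable at each time. Any regular solution with this initial state has the same $U$.
\end{thm}

Thus, if the initial data converge to $U_0$ in energy, and if $\eps\to0$ and $\eps\nu\to0$, the MHD solutions follow the Grad--Hogan evolution during $T/\eps$ Alfv\'en times. When $\nu=O(\eps)$ and $\cK(0)+\cD(0)=O(\eps^2)$, the error on $(\rho,B)$ is $O(\eps)$ in $L^2$. The condition $J_0\times n=0$ is the boundary condition itself, and no higher compatibility condition is required. For a nested equilibrium it means $h'(0)=g'(0)=0$.

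\begin{remark}\rm
Here is a family of admissible data. For $b\in[0,1]$ and $R_0>0$, let $\psi>0$ be the first Dirichlet eigenfunction of $j=\Lambda(bR^2/R_0^2+1-b)\psi$. Take $\mathsf p=p_0+\Lambda b\psi^2/(2R_0^2)$ and $g^2=I_0^2+\Lambda(1-b)\psi^2$, with any $p_0,I_0>0$. Then $\mathcal Q\ge0$, and $\mathcal Q=0$ forces $\phi=c\psi$ and $H''\varrho=h'\phi$. The constraint with $\rho f_1=\psi$ and $f_2=0$ gives $c=0$. Hence this equilibrium is stable. It is nested if $D=D_0+(R_0,0)$, where $\partial D_0$ has positive curvature and $R_0$ is large. Indeed, after normalization, $\psi$ is $C^2$ close to the first Dirichlet eigenfunction of the Laplacian on $D_0$, whose critical point is unique and nondegenerate \cite{CC}.
\end{remark}

\begin{remark}\rm
Perturbations which break the axial symmetry are not considered. Theorem \ref{ThmEx} is local in the resistive time and requires a single magnetic axis. Theorem \ref{ThmConv} holds as long as the limit stays regular and stable, and it makes no assumption on the topology of the surfaces.
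\end{remark}

The paper is organized as follows. Section \ref{Prelim} contains the balance of the Casimirs for weak solutions, and Section \ref{Formal} the formal limit. Theorem \ref{ThmConv} is proved in Section \ref{Conv}. In Section \ref{Reform} we eliminate the multiplier by averaging. The linearization of the averaged model is studied in Section \ref{Lin}, and Theorem \ref{ThmEx} is proved in Section \ref{Exist}.

\section{Preliminaries}\label{Prelim}

\begin{defi}\label{Weak}
A weak solution on $[0,T]$ is an axisymmetric triple such that $0\le\rho\in C_w([0,T];L^\gamma)$, $w\in L^2(0,T;H^1)$, $\sqrt\rho\,w\in L^\infty(0,T;L^2)$, $B\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$, $\Div B=0$, $w\cdot n=B\cdot n=0$, and such that for almost every $t$
\begin{gather}
\Big[\int\rho f\Big]_0^t=\int_0^t\!\!\int\rho(\partial_tf+w\cdot\nabla f),\label{W1}\\
\eps^2\Big[\int\rho w\cdot V\Big]_0^t=\int_0^t\!\!\int\eps^2\rho w\cdot(\partial_tV+w\cdot\nabla V)+p\Div V+V\cdot(J\times B)-\mu S(w):\nabla V,\label{W2}\\
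\Big[\int B\cdot\Theta\Big]_0^t=\int_0^t\!\!\int B\cdot\partial_t\Theta+(w\times B-J)\cdot\curl\Theta,\label{W3}\\
\Big[\frac{\eps^2}2\int\rho|w|^2+\cE[U]\Big]_0^t+\int_0^t\!\!\int|J|^2+\mu S(w):\nabla w\le0.\label{W4}
\end{gather}
The test functions $f,V,\Theta$ are axisymmetric and Lipschitz. The only boundary condition on them is $V\cdot n=0$.
\end{defi}

This is the usual class of finite energy solutions, see \cite{DF,HW} for such constructions. Theorem \ref{ThmConv} is an a priori estimate and does not depend on the way the solution is obtained.

Taking $\Theta$ poloidal and then toroidal, we see that \eqref{W3} is equivalent to
\begin{gather}
\partial_t\psi=R^2e\cdot(w\times B-J)=-w\cdot\nabla\psi-j,\label{psi}\\
\partial_t(R^{-2}I)+\Div\big(R^{-2}(Iw-\nabla I)\big)=B\cdot\nabla(w\cdot e),\qquad \partial_nI=0,\label{I}
\end{gather}
the second line being understood weakly. Since $D$ is two-dimensional and $\psi\in L^2H^2$, we have $w,\nabla\psi\in L^2L^4$. Hence $\partial_t\psi\in L^1L^2$ and $\psi\in C([0,T];L^2)$.

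\begin{lemma}\label{Cas}
Let $f=f(t,s)$, with $f,f',f''$ bounded and $\partial_tf\in L^1(0,T;L^\infty)$. If $(U,w)$ has the integrability of Definition \ref{Weak} and satisfies \eqref{W1} and \eqref{W3}, then
\[
\ddt\cC_f[U]=\cC_{\partial_tf}[U]-\int J\cdot\cJ_f[U].
\]
\end{lemma}

\begin{proof}
The functions $f_i(t,\psi)$ have their time derivative in $L^1L^2$ and their gradient in $L^2L^4$. Moreover $\rho,B\in L^\infty L^2$ and $\rho w,\,w\times B\in L^2L^{4/3}$. By density, we may use $f_1(t,\psi)$ in \eqref{W1} and $\Theta=f_2(t,\psi)e$ in \eqref{W3}. By \eqref{psi}, the first choice gives
\[
\ddt\int\rho f_1=\int\rho\,\partial_tf_1-\int\rho f_1'\,j .
\]
For the second one, $\curl\Theta=f_2'(B-Ie)$, and \eqref{psi} gives
\[
\ddt\int R^{-2}If_2=\int R^{-2}I\,\partial_tf_2+\int f_2'\,(w\times B-J)\cdot B .
\]
We add these identities and use $j=R^2e\cdot J$.
\end{proof}

\section{Formal derivation of the limit model}\label{Formal}

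Letting $\eps,\mu\to0$ in \eqref{mom}, we obtain $\nabla p=J\times B$. The parallel and toroidal components of this equation say that $\rho$ and $I$ are constant along the magnetic lines. For nested surfaces they are therefore functions of $\psi$. The remaining component is the Grad--Shafranov equation in \eqref{GS}, which also reads $J=\cJ_k[U]$. Conversely, since $R^2e\times B=\nabla\psi$, every state satisfies
\begin{equation}\label{force}
\cJ_k[U]\times B=\rho\nabla h(\psi),
\end{equation}
so that \eqref{GS} implies $\nabla p=J\times B$.

The limit model has no evolution equation for $w$. The velocity is a multiplier for the constraint, and it disappears from the averages of Lemma \ref{Cas}.

\begin{pro}\label{Bal}
A regular solution satisfies
\[
\ddt(\cE-\cC_k)[U]=-\cC_{\partial_tk}[U],\qquad \ddt\cE[U]=-\int|J|^2 .
\]
In particular it is a weak solution with $\eps=\mu=0$.
\end{pro}

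\begin{proof}
The first identity holds because $U(t)$ is a critical point of $\cE-\cC_{k(t)}$. The second one then follows from Lemma \ref{Cas} and $J=\cJ_k[U]$.
\end{proof}

\section{Convergence result}\label{Conv}

Let $(U,w)$ be a regular solution. To lighten the notation, we write $(\tilde U,\tilde w)$ for $(U^\eps,w^\eps)$. We set $\delta\rho=\tilde\rho-\rho$, $\delta B=\tilde B-B$, and so on, and $\phi=\tilde\psi-\psi$. Norms without index are those of $L^2$. The hypotheses on $p$ and Poincar\'e's inequality give
\begin{equation}\label{basic}
\|\delta\rho\|^2+\|\delta B\|^2+\|\phi\|_{H^1}^2+\int\big|p[\tilde\rho|\rho]\big|\le C\cD .
\end{equation}
Since $U$ is a critical point of $\cE-\cC_k$, the modulated energy is
\[
\cF:=(\cE-\cC_k)[\tilde U]-(\cE-\cC_k)[U]=\cD-\cC_k[\tilde U|U].
\]
Writing $\delta h=h(\tilde\psi)-h(\psi)$ and $\delta g=g(\tilde\psi)-g(\psi)$, we have
\begin{equation}\label{Crel}
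\cC_k[\tilde U|U]=\int\delta\rho\,\delta h+\rho\,h[\tilde\psi|\psi]+R^{-2}\big(\delta I\,\delta g+I\,g[\tilde\psi|\psi]\big)=O\big(\sqrt\cD\,\|\phi\|+\|\phi\|^2\big).
\end{equation}
We fix a sequence $(f^i)$ of pairs of $C_c^\infty(\R)$ functions which is dense for the $C^1$ convergence on compact sets. We set $m_i=\cC_{f^i}[\tilde U]-\cC_{f^i}[U]$.

\begin{lemma}\label{Coer}
(i) The set of times at which $U(t)$ is stable is open in $[0,T]$.

(ii) If $U(t)$ is stable for all $t\in[0,T]$, there is an integer $L$ such that, for all $t$ and all states $\tilde U$ of finite energy with $\|\phi\|\le1/L$,
\[
\cF+L\sum_{i\le L}m_i^2\ge\frac{\cD}{L}.
\]
\end{lemma}

\begin{proof}
We begin with (ii). Assume that the inequality fails for every $L$, at a time $t_L$ and for a state $\tilde U_L$. By \eqref{Crel}, we have $0<\cD_L\le C\|\phi_L\|^2\to0$ and $L\sum_{i\le L}m_i^2\le C\cD_L$. Up to a subsequence, $t_L\to t$, and $(\tilde U_L-U(t_L))/\sqrt{\cD_L}$ converges weakly in $L^2\times H^1_0\times L^2$ to some $\dot U=(\varrho,\dot\psi,\iota)$. The second component converges strongly in $L^4$.

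Since $m_i/\sqrt{\cD_L}\to\mathrm d\cC_{f^i}[U(t)]\dot U$, the direction $\dot U$ satisfies all the constraints. The expression \eqref{Crel} gives
\[
\tfrac12\mathrm d^2\cC_k(\dot U,\dot U)=\lim\cC_k[\tilde U_L|U]/\cD_L\ge1 ,
\]
and in particular $\dot U\ne0$. For any bounded function $\chi$, Young's inequality gives
\[
\cD_L^{-1}H[\tilde\rho_L|\rho]\ge\chi\,\frac{\delta\rho_L}{\sqrt{\cD_L}}-\frac{\chi^2}{2H''(\rho)}-o(1)
\]
uniformly in space. We integrate, pass to the limit and optimize in $\chi$. Together with the weak lower semicontinuity of the magnetic energy, this yields $\frac12\mathrm d^2\cE(\dot U,\dot U)\le1$. Therefore $\mathcal Q(\dot U)\le0$, which contradicts the stability.

For (i), let $t_L\to t$, and let $\dot U_L$ be constrained directions at time $t_L$, with $\mathcal Q(\dot U_L)\le0$ and $\mathrm d^2\cE(\dot U_L,\dot U_L)=1$. As above, a weak limit is a nonzero constrained direction at time $t$ with $\mathcal Q\le0$.
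\end{proof}

We now compute the balance of $\cF$. We introduce
\[
K=\tilde J-\cJ_k[\tilde U]=\delta J-\delta\cJ_k,\qquad
\mathcal M=\int w\cdot(\tilde J\times\tilde B)+p(\tilde\rho)\Div w .
\]
Thus $\mathcal M$ is the force acting on the solution $\tilde U$, tested against the multiplier $w$. We also define the function
\[
\Lambda[\tilde U]=\tilde\rho\,(\partial_th+h'\partial_t\psi)(\tilde\psi)+R^{-2}\tilde I\,(\partial_tg+g'\partial_t\psi)(\tilde\psi)+\partial_t\rho\;h(\tilde\psi)+R^{-2}\partial_tI\;g(\tilde\psi).
\]
Here only the profiles and their derivatives are evaluated at $\tilde\psi$, while $\partial_t\psi,\partial_t\rho,\partial_tI$ are those of the limit solution.

\begin{pro}\label{Ident}
The following inequality holds after integration over $[0,t]$, for almost every $t$:
\begin{multline*}
\ddt(\cK+\cF)+\int\delta J\cdot K+\mu\int S(\tilde w):\nabla\tilde w\\
\le\mathcal M-\int\Big(\Lambda[\tilde U|U]+p[\tilde\rho|\rho]\Div w+\delta\rho\,w\cdot\nabla\delta h+w\cdot(K\times\delta B)\Big).
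\end{multline*}
\end{pro}

\begin{proof}
Let $E=J-w\times B$ be the limit electric field. By \eqref{W4}, Lemma \ref{Cas} and Proposition \ref{Bal}, the left hand side is bounded by $T_1+T_2$, where
\[
T_1=-\int E\cdot K-\cC_{\partial_tk}[\tilde U]+\cC_{\partial_tk}[U],\qquad T_2=-\int(w\times B)\cdot K .
\]

The limit satisfies $R^2e\cdot E=-\partial_t\psi$, and $\int E\cdot\curl\Theta=-\int\partial_tB\cdot\Theta$ for all $\Theta\in H^1$. The choice $\Theta=\delta B$ gives
\[
-\int E\cdot\delta J=\int R^{-2}(\partial_tI\,\delta I+\partial_tj\,\phi).
\]
Since $g'(\tilde\psi)\tilde B=\curl(g(\tilde\psi)e)+g'(\tilde\psi)\tilde Ie$, we also have
\[
\int E\cdot\cJ_k[\tilde U]-\cC_{\partial_tk}[\tilde U]=\int\partial_t\rho\;h(\tilde\psi)-\Lambda[\tilde U],
\]
and the same formula holds with $U$ in place of $\tilde U$. Differentiating \eqref{GS} in time, we find
\[
\mathrm d\Lambda[U](\tilde U-U)=H''(\rho)\,\partial_t\rho\,\delta\rho+R^{-2}(\partial_tI\,\delta I+\partial_tj\,\phi).
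\]
Consequently
\begin{equation}\label{T1}
T_1=-\int\partial_t\rho\,\big(H''(\rho)\delta\rho-\delta h\big)-\int\Lambda[\tilde U|U].
\end{equation}

Next, $T_2=\int w\cdot(K\times\tilde B)-\int w\cdot(K\times\delta B)$. By \eqref{force},
\[
\int w\cdot(K\times\tilde B)=\mathcal M-\int p(\tilde\rho)\Div w-\int\tilde\rho\,w\cdot\nabla h(\tilde\psi).
\]
We insert $p(\tilde\rho)=p(\rho)+\rho H''(\rho)\delta\rho+p[\tilde\rho|\rho]$ and $h(\tilde\psi)=H'(\rho)+\delta h$. The terms of order zero add up to $-\int\Div(p(\rho)w)=0$. By \eqref{mass}, the terms of order one are
\[
-\int H''(\rho)\,\delta\rho\,\Div(\rho w)-\int\rho w\cdot\nabla\delta h=\int\partial_t\rho\,\big(H''(\rho)\delta\rho-\delta h\big).
\]
They cancel the first integral in \eqref{T1}, and the remaining terms are those of the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConv}]
We take $\delta\le1$. By \eqref{W4} and the conservation of mass, $\cK$, $\cD$ and $\int\tilde\rho$ are bounded. For $f=k$ or $f=f^i$, $i\le L$, we have $|\delta\cJ_f|\le C(|\delta\rho|+|\delta B|+|\phi|)$. Moreover
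\[
|\nabla\delta h|\le C(|\phi|+|\nabla\phi|),\qquad |\Lambda[\tilde U|U]|\le C\ell\,|\phi|\,(|\delta\rho|+|\delta I|+|\phi|).
\]
Proposition \ref{Ident} and \eqref{basic} thus give
\[
\ddt(\cK+\cF)+\frac12\|\delta J\|^2+\mu\int S(\tilde w):\nabla\tilde w\le\mathcal M+C\ell\,\cD .
\]
By density we may take $V=w$ in \eqref{W2}. The form $\int S(\cdot):\nabla\cdot$ is symmetric and nonnegative, so that
\[
\mathcal M\le\eps^2\ddt\int\tilde\rho\,\tilde w\cdot w+C\ell(\cK+\eps^2)+\mu\int S(\tilde w):\nabla\tilde w+C\mu\|\nabla w\|^2 .
\]
By Lemma \ref{Cas}, $m_i'=-\int\delta J\cdot\cJ_{f^i}[\tilde U]+J\cdot\delta\cJ_{f^i}$. Hence $|m_i'|\le C(\|\delta J\|+\sqrt\cD)$, while $|m_i|\le C\sqrt\cD$. It follows that
\[
\mathcal H=\cK+\cF+L\sum_{i\le L}m_i^2-\eps^2\int\tilde\rho\,\tilde w\cdot w
\]
satisfies, for almost every $t$,
\[
\mathcal H(t)+\frac14\int_0^t\|\delta J\|^2\le\mathcal H(0)+C(\eps^2+\mu)+C\int_0^t\ell\,(\cK+\cD).
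\]
We have $\mathcal H(0)\le C(\cK(0)+\cD(0)+\eps^2)$. As long as $\|\phi\|\le1/L$, Lemma \ref{Coer} gives $\mathcal H\ge\frac12\cK+\cD/L-C\eps^2$, and Gronwall's lemma yields the claimed estimate. On such an interval, $\|\phi\|^2\le C\delta$. Since $\|\phi\|$ is continuous in time, the interval is the whole of $[0,T]$ when $\delta$ is small.
\end{proof}

\section{Reformulation of the limit model}\label{Reform}

Let $U_0$ be as in Theorem \ref{ThmEx}. We use the isochore Morse lemma \cite{CV} near the axis, and action--angle variables elsewhere. They provide a smooth diffeomorphism from a closed disc $\overline\D=\{|y|\le r_0\}$ onto $\overline D$, which carries $\mathrm dy$ to $R\,\mathrm dR\,\mathrm dZ$, and in which $\psi_0$ is a radial function $\Psi_0$. From now on we identify $D$ with $\D$. The divergence becomes the flat one, $R$ is a smooth function of $y$, and $B\cdot\nabla=\pm\nabla^\perp\psi\cdot\nabla$. The quantity $R^{-2}|\nabla\psi|^2$ becomes $a\nabla\psi\cdot\nabla\psi$, with a smooth positive definite matrix $a$.

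Let $(r,\theta)$ be polar coordinates on $\D$. We denote by $P$ the average in $\theta$, and we set $Q=1-P$. For a vector field $V$, we put $\vec PV=y\,P(y\cdot V)/r^2$. This is the average of $V$ under the action of $O(2)$, and $P\Div V=\Div\vec PV$. The fields with $\vec PV=V$ are called radial.

We look for a diffeomorphism $\Xi=\mathrm{id}+\xi(t,\cdot)$ of $\overline\D$, with $\xi=0$ on $\partial\D$, such that $\Psi=\psi\circ\Xi$ is radial. We keep the letters $\rho,I,p$ for the compositions with $\Xi$, which are radial too. We set
\[
v=\det\nabla\Xi,\quad R_\xi=R\circ\Xi,\quad a_\xi=v\,(\nabla\Xi)^{-1}(a\circ\Xi)\,{}^t(\nabla\Xi)^{-1},\quad \av f=\frac{P(vf)}{Pv}.
\]
For a radial function $f$, we write $f_\Psi=\partial_rf/\partial_r\Psi$. The surfaces are labelled by the mass that they enclose, and the toroidal flux is described by a radial field $A$. The static part of the model is
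\begin{equation}\label{static}
\rho\,Pv=\rho_0,\qquad I\,P(vR_\xi^{-2})=\Div A,\qquad -\Div(a_\xi\nabla\Psi)=v\,(p_\Psi+R_\xi^{-2}II_\Psi).
\end{equation}
The second equation at $t=0$ defines $A_0$. The averaged evolution equations are
\begin{equation}\label{dyn}
\partial_t\Psi=-\av{R_\xi^2}p_\Psi-II_\Psi,\qquad \partial_tA=\alpha\nabla I-I\kappa\,(Pv)\nabla p,
\end{equation}
with $\Psi=0$ and $A=A_0$ on $\partial\D$. The coefficients are
\[
\alpha=\frac{P(a_\xi y\cdot y)}{r^2}>0,\qquad \kappa=\frac{\av{R_\xi^2}\av{R_\xi^{-2}}-1}{|\nabla\Psi|^2}\ge0,
\]
and $\kappa$ is the Pfirsch--Schl\"uter factor.

We introduce $F=-P\Div(a_\xi\nabla\Psi)$ and $G=-\nabla I$. By \eqref{static},
\begin{equation}\label{pF}
\nabla p=\frac F{Pv}\nabla\Psi+\av{R_\xi^{-2}}IG .
\end{equation}
In terms of $u=(\Psi-\Psi_0,A-A_0)$, the system \eqref{dyn} becomes
\begin{equation}\label{grad}
\partial_tu=-\M\begin{pmatrix}F\\G\end{pmatrix},\qquad
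\M=\begin{pmatrix}\rho\av{R_\xi^2}/\rho_0&I\kappa\,{}^t\nabla\Psi\\ I\kappa\nabla\Psi&\big(\alpha+I^2\kappa P(vR_\xi^{-2})\big)\mathrm{Id}\end{pmatrix}.
\end{equation}
On radial pairs, $\M$ acts as a symmetric $2\times2$ matrix with determinant $\alpha\rho\av{R_\xi^2}/\rho_0+I^2\kappa>0$. It is therefore positive definite, including on the axis.

We now recover the multiplier. Given $\ell\in L^1(0,T)$, $\ell\ge1$, let $\cR$ be the class of functions on $[0,T]\times\overline\D$ such that
\[
|f|+\|\nabla f(t)\|_{L^2}\le C,\qquad |\nabla f|+|\partial_tf|\le C\ell(t).
\]
It is an algebra. It is stable under smooth functions, under $P$, and under the operator
\[
\partial_\theta^{-1}f(r,\theta)=\frac1{2\pi}\int_0^{2\pi}s\,f(r,\theta+s)\,\mathrm ds,
\]
which satisfies $\partial_\theta\partial_\theta^{-1}f=Qf$.

\begin{pro}\label{Mult}
Consider a solution of \eqref{static} and \eqref{dyn} for which $\rho$, $v$ and $-\partial_r\Psi/r$ have positive lower bounds. Assume that $f,\nabla f,\nabla^2f,\partial_tf\in\cR$ for $f=\xi,\Psi,\rho,I$, and that $\nabla\partial_t\xi,\nabla\partial_t\Psi\in\cR$. Assume that the same holds near $y=0$ for the space derivatives of these functions up to order $20$. Then $U=(\rho,\Psi,I)\circ\Xi^{-1}$ is, with a suitable velocity, a regular solution.
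\end{pro}

\begin{proof}
The divisions by $\nabla\Psi$ below are performed near $y=0$ by Taylor's formula. The extra regularity near this point makes them harmless.

By \eqref{static}, each $U(t)$ is an equilibrium. The functions $I_{\Psi\Psi}$ and $H'(\rho)_{\Psi\Psi}$ belong to $\cR$, and this gives the bounds on $k$ over $[0,\max\Psi(t)]$. We extend $k$ to $\R$ by a fixed extension operator in the variable $\psi/\max\Psi(t)$. On $\partial\D$ we have $\partial_tu=0$. Hence $F=0$ and $G=0$ there, which means $p_\Psi=I_\Psi=0$.

We write the poloidal part of $w\circ\Xi$ as $\partial_t\xi+(\nabla\Xi)W$, and we set $\omega=(w\cdot e)\circ\Xi$. Equations \eqref{psi}, \eqref{mass} and \eqref{I} become
\begin{gather}
\partial_t\Psi+W\cdot\nabla\Psi=-R_\xi^2p_\Psi-II_\Psi,\qquad \partial_t(\rho v)+\Div(\rho vW)=0,\label{w1}\\
\partial_t(vR_\xi^{-2}I)+\Div(vR_\xi^{-2}IW-a_\xi\nabla I)=\pm\frac{\partial_r\Psi}r\,\partial_\theta\omega .\label{w2}
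\end{gather}
Choose a field $b$ with $b,\nabla b\in\cR$ and $b\cdot\nabla\Psi=R_\xi^2-\av{R_\xi^2}$. Then $W_1=-p_\Psi b$ solves the first equation in \eqref{w1}, and it vanishes on $\partial\D$. The function $f=\partial_t(\rho v)+\Div(\rho vW_1)$ belongs to $\cR$. Moreover $Pf=0$, because $P(\rho v)=\rho_0$ and $P(vW_1\cdot\nabla\Psi)=0$. Let $y^\perp$ be the field such that $y^\perp\cdot\nabla=\partial_\theta$. Then
\[
W=W_1-\frac{\partial_\theta^{-1}f}{\rho v}\,y^\perp
\]
solves both equations in \eqref{w1}.

By the definition of $\kappa$, we have $\vec P(vR_\xi^{-2}IW)=I\kappa(Pv)\nabla p$. Also $\vec P(a_\xi\nabla I)=\alpha\nabla I$. By \eqref{dyn}, the left hand side of \eqref{w2} has zero average. It belongs to $\cR$, since the tangential part of $W$ is only differentiated in $\theta$. So \eqref{w2} has a solution $\omega\in\cR$. The resulting velocity is tangent to the wall, and it has the bounds of Definition \ref{Reg}.
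\end{proof}

\section{Analysis of the averaged model}\label{Lin}

\subsection{Function spaces}

Let $Z$ denote the fields $(r_0^2-r^2)\partial_1$, $(r_0^2-r^2)\partial_2$ and $\partial_\theta$, which are tangent to $\partial\D$. For integers $s,m\ge0$, let $\sH^s_m$ be the space of functions such that $Z^\beta f\in H^s(\D)$ for $|\beta|\le m$. Its norm is denoted by $\|\cdot\|_{s,m}$. We fix $N=30$ and we set
\[
\sH^s=\sH^s_N,\qquad \sX^s=\{f:\ y_1f,\ y_2f\in\sH^s\}.
\]
The two spaces differ only at the origin. The operators $P$ and $\vec P$ are bounded on both. If $f\in\sH^{s+1}$ is radial, then $\partial_rf/r\in\sX^s$.

\begin{lemma}\label{Calc}
(i) We have $\sH^{s+1}\subset\sX^{s+1}\subset\sH^s\cap C^s(\overline\D)$ and $\nabla\sX^{s+1}\subset\sX^s$. The spaces $\sH^{s+1}$ and $\sX^{s+1}$ are algebras, on which the composition with a smooth function is a smooth map. The elements of $\sX^{s+1}$ are multipliers of $\sH^s$ and of $\sX^s$.

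(ii) If $f\in\sH^s\cap\sX^1$, $f(0)=0$ and $\tilde f\in\sX^s$, then $f\tilde f\in\sH^s$.

(iii) There is a linear operator $\cT$, independent of $s$ and bounded from $\{f\in\sH^s:f(0)=0\}$ to $(\sX^s)^2$, such that $y\cdot\cT f=f$. Moreover $\cT f=yf/r^2$ near $\partial\D$.
\end{lemma}

\begin{proof}
We first work in an annulus near $\partial\D$. If $f\in\sH^1$, then $Z^\beta f$ is bounded for $|\beta|<N$, and it belongs to $L^\infty_rL^2_\theta$ for $|\beta|=N$. If $f\in\sH^0$, then $Z^\beta f\in L^2_rL^\infty_\theta$ for $|\beta|<N$. The formulas of Leibniz and Fa\`a di Bruno give (i) and (ii) in this region.

In the interior, the formula $f(y)=\int_0^1\Div(yf)(\tau y)\,\tau\,\mathrm d\tau$ shows that $f\in\sX^s$ is equivalent to
\[
f\in H^{N+s-1},\qquad r\,\nabla^{N+s}f\in L^2 .
\]
In a derivative of a product, either one factor carries all the derivatives, and it receives the weight $r$, or all the factors have order at most $N+s-1$. In both cases all the factors but one are bounded. This gives (i). For (ii), the weight is supplied by $|f|\le Cr$.

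For (iii), a cut-off reduces the problem to $f\in H^m(\R^2)$, $m\ge2$, with $\int\hat f=0$. Let $O_0$ be the unit disc in the Fourier variable, and let $O_i$, $i\ge1$, be the successive dyadic annuli. We set $\beta_i=\mathbf 1_{O_i}/|O_i|$ and $c_i=\sum_{l>i}\int_{O_l}\hat f$, so that $c_{-1}=0$. The functions
\[
g_i=\hat f\,\mathbf 1_{O_i}+c_i\beta_{i+1}-c_{i-1}\beta_i
\]
have zero mean, and their sum is $\hat f$. Young's inequality for sequences gives $\sum_i4^{im}\|g_i\|^2\le C\|f\|_{H^m}^2$. Bogovskii's operator \cite{Galdi} provides $V_i\in H^1_0(O_i\cup O_{i+1})$, linear in $g_i$, with $\Div V_i=g_i$ and $\|\nabla V_i\|+2^{-i}\|V_i\|\le C\|g_i\|$. Up to a constant factor, the inverse Fourier transform of $\sum V_i$ is a field $\xi$ with $y\cdot\xi=f$, $\xi\in H^{m-1}$ and $y\otimes\xi\in H^m$. We take its real part.
\end{proof}

We denote by $\sU^s$ the space of radial pairs $(\Psi,A)$ in $\sH^s$, and by $\sU^s_0$ the subspace of those which vanish on $\partial\D$. We parametrize the surfaces by
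\[
\xi=\cT\eta,\qquad \eta\in\sH^{s+2}\cap H^1_0,\quad \eta(0)=0,
\]
and we take $\rho,I$ radial in $\sH^{s+1}$. The system \eqref{static} is equivalent to $\cS=0$, where
\begin{gather*}
\cS_1=\rho Pv-\rho_0,\qquad \cS_2=\frac{\rho_0}{\rho}I\av{R_\xi^{-2}}-\Div A,\\
\cS_3=-\Div(a_\xi\nabla\Psi)-v\,(p_\Psi+R_\xi^{-2}II_\Psi).
\end{gather*}

\begin{lemma}\label{Smooth}
Let $s\in\{0,1,2\}$ and $u\in\sU_0^{s+2}$. Near the point $(\eta,\rho,I,u)=(0,\rho_0,I_0,0)$, the following maps are smooth:
\[
\cS\in P\sX^{s+1}\times P\sH^{s+1}\times(\sH^s+P\sX^s),\qquad (F,G)\in\sU^s,\qquad \M\in\sX^{s+1}.
\]
The first column of $\M$, hence also its first row, is smooth with values in $\sH^{s+1}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{Calc} repeatedly. We have $\xi,R_\xi\in\sX^{s+2}$, and the functions $v$, $a_\xi$, $\partial_r\Psi/r$ and $r/\partial_r\Psi$ belong to $\sX^{s+1}$. Hence $a_\xi\nabla\Psi\in y\,\sX^{s+1}\subset\sH^{s+1}$. Likewise $\alpha y=\vec P(a_\xi y)\in\sH^{s+1}$, so that $\alpha\in\sX^{s+1}$.

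We have $p_\Psi,I_\Psi\in P\sX^s$. Subtracting from $v$ and from $vR_\xi^{-2}$ their values at the origin, and using (ii), we obtain $\cS_3\in\sH^s+P\sX^s$. In the same way,
\[
\av{R_\xi^{\pm2}}=R_\xi^{\pm2}(0)+P\Big[\big(R_\xi^{\pm2}-R_\xi^{\pm2}(0)\big)\frac v{Pv}\Big]\in\sH^{s+1}.
\]
Finally $\av{R_\xi^2}\av{R_\xi^{-2}}-1=-P(y\cdot V)$, where
\[
V=\big(R_\xi^2-\av{R_\xi^2}\big)\,\frac v{Pv}\,\cT\big(R_\xi^{-2}-R_\xi^{-2}(0)\big).
\]
By (ii), $V\in\sH^{s+1}$. Thus $\kappa y=-(r/\partial_r\Psi)^2\,\vec PV$ gives $\kappa\in\sX^{s+1}$ and $\kappa\nabla\Psi\in\sH^{s+1}$. All these operations are smooth maps between the spaces involved.
\end{proof}

\subsection{The linearized model}

In this subsection all the coefficients are those of $U_0$. They are smooth, and we drop the index $0$. A dot denotes a first variation. We decompose the displacement by setting
\[
\zeta=\vec P\xi,\qquad \chi=Q(\xi\cdot\nabla\Psi),\qquad\text{so that}\quad \xi\cdot\nabla\Psi=\chi+\zeta\cdot\nabla\Psi .
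\]
For a smooth function $f$, let $b_f$ be a smooth field with $b_f\cdot\nabla\Psi=f-f(0)$. Since $P\Div V$ depends only on $P(V\cdot\nabla\Psi)$, we have
\begin{equation}\label{Pdiv}
P\Div(f\xi)=\Div(\zeta\,Pf)+P\Div(\chi\,b_f).
\end{equation}
The equations $\dot\cS_1=\dot\cS_2=0$ read
\begin{equation}\label{lin12}
\dot\rho=-\rho\Div\zeta,\qquad \dot I\,P(R^{-2})=\Div\dot A-I\,P\Div(R^{-2}\xi).
\end{equation}
The first one, with $\dot\rho\in\sH^{s+1}$, implies that the radial field $\zeta$ belongs to $\sH^{s+2}$. The solutions of \eqref{lin12} are thus in one-to-one correspondence with the elements of $\mathbb V\cap\sH^{s+2}$, where
\[
\mathbb V=\{Y=(\chi,\zeta,\dot\Psi,\dot A)\in H^1_0:\ P\chi=0,\ \text{and }\zeta,\dot\Psi,\dot A\text{ are radial}\}.
\]
The converse correspondence is $\eta=\chi\,r/\partial_r\Psi+y\cdot\zeta$. We write $\dot u=(\dot\Psi,\dot A)$, and we denote by $\mathbb V_0$ the subspace $\dot u=0$.

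To each $Y\in\mathbb V$ we associate, through \eqref{Pdiv} and \eqref{lin12}, the functions
\[
\phi=\dot\Psi-\chi-\zeta\cdot\nabla\Psi,\qquad \pi=H''(\rho)\dot\rho-h'\dot\Psi,\qquad \sigma=\dot I-g'\dot\Psi .
\]
They are the variations of $\psi$ at a fixed point of space, and of the profiles $h,g$ at a fixed value of $\psi$. Since $\cS_3$ is the pull-back of a density which vanishes for $U_0$, its variation is the Eulerian one:
\[
\dot\cS_3=-\Div(a\nabla\phi)-R^{-2}\mathsf V\phi-(\rho\pi)_\Psi-R^{-2}(I\sigma)_\Psi .
\]
We consider on $\mathbb V$ the symmetric form
\[
\mathfrak a(Y,\underline Y)=\int a\nabla\phi\cdot\nabla\underline\phi-R^{-2}\mathsf V\phi\,\underline\phi+\frac{\pi\,\underline\pi}{H''(\rho)}+R^{-2}\sigma\,\underline\sigma ,
\]
and we denote by $\cL$ the associated second order operator. For $\underline Y\in\mathbb V_0$ we have $\underline\phi=-\underline\xi\cdot\nabla\Psi$. Integrating by parts and using \eqref{lin12}, we obtain
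\begin{equation}\label{weakS}
\mathfrak a(Y,\underline Y)=\int\dot\cS_3\,\underline\phi,\qquad \underline Y\in\mathbb V_0 .
\end{equation}
Testing instead with $\underline\chi=0$ and $\underline\zeta=0$, we find that the $\dot u$-component of $\cL Y$ is
\[
\big(-P\Div(a\nabla\phi),\ -\nabla\sigma\big)
\]
plus terms of order at most one in $Y$. On the other hand,
\[
\dot F=-P\Div(a\nabla\phi)+P\Div(R^{-2}j\,\xi),\qquad \dot G=-\nabla\sigma-\nabla(g'\dot\Psi).
\]
In view of \eqref{Pdiv}, we conclude that
\begin{equation}\label{principal}
\big\|(\dot F,\dot G)-(\cL Y)_{\dot u}\big\|_{\sH^{s+1}}\le C\|Y\|_{\sH^{s+2}} .
\end{equation}

\begin{lemma}\label{Gard}
The form $\mathfrak a$ is coercive on $\mathbb V_0$. For $z_1$ large, $\mathfrak a(Y,Y)+z_1\|\dot u\|^2$ is coercive on $\mathbb V$.
\end{lemma}

\begin{proof}
We argue modulo $\|Y\|_{L^2}$. The function $\pi$ controls $\|\Div\zeta\|=\|\nabla\zeta\|$. Then $\nabla\phi$ controls $\nabla(\dot\Psi-\chi)$, whose two parts are orthogonal. Then $\sigma$ controls $\|\Div\dot A\|=\|\nabla\dot A\|$. This proves G\aa rding's inequality on $\mathbb V$. By compactness, it remains to show that $\mathfrak a>0$ on $\mathbb V_0\setminus\{0\}$.

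For $Y\in\mathbb V_0$, let $\dot U=(\dot\rho+\rho_\Psi\phi,\ \phi,\ \dot I+g'\phi)$. By \eqref{Q}, $\mathfrak a(Y,Y)=\mathcal Q(\dot U)$. For smooth $Y$, an integration by parts and \eqref{lin12} give
\[
\mathrm d\cC_f[U]\dot U=\int f_1\,(\dot\rho+\rho\Div\xi)+f_2\,\big(R^{-2}\dot I+I\Div(R^{-2}\xi)\big)=0 ,
\]
and this extends to $\mathbb V_0$ by density. If $\dot U=0$, then $\phi=0$ and $\Div\zeta=0$, so that $Y=0$. The stability of $U_0$ concludes the proof.
\end{proof}

\begin{lemma}\label{Ell}
(i) Let $\mathbb W$ be $\mathbb V$ or $\mathbb V_0$, and let $\cL_{\mathbb W}$ be the operator associated with $\mathfrak a$ on $\mathbb W$. If $Y\in\mathbb W$ and $\cL_{\mathbb W}Y\in\sH^s_m$, then $Y\in\sH^{s+2}_m$ and
\[
\|Y\|_{s+2,m}\le C\big(\|\cL_{\mathbb W}Y\|_{s,m}+\|Y\|\big).
\]

(ii) Let $\operatorname{Re}z$ be large, and let $f\in\sH^0_m$ have the symmetries of $\mathbb V$. The problem $\cL Y+z\,(0,0,\M^{-1}\dot u)=f$ has a unique solution in the complexified space $\mathbb V$, and
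\[
\|Y\|_{2,m}+|z|\,\|\dot u\|_{0,m}\le C\|f\|_{0,m}.
\]
\end{lemma}

\begin{proof}
We use Nirenberg's method, with three operators which commute with $P$ and $\vec P$ and preserve $H^1_0$:
\[
\Gamma_1=\text{the generator of the rotations},\quad \Gamma_2=\vartheta_1(r_0-r)\partial_r,\quad \Gamma_3=\vartheta_0(1-\Delta)^{1/2}\vartheta_0 .
\]
Here $\vartheta_0,\vartheta_1$ are radial cut-off functions. The first one vanishes near $\partial\D$ and equals $1$ for $r\le2r_0/3$. The second one vanishes near $0$ and equals $1$ for $r\ge r_0/3$. A function belongs to $\sH^s_{m+1}$ if and only if it belongs to $\sH^s_m$ together with its images by the $\Gamma_i$.

We regularize $\Gamma_1$ and $\Gamma_2$ by difference quotients along their flows, and $\Gamma_3$ by inserting the factor $(1-\delta\Delta)^{-1/2}$. The resulting operators $\Gamma_i^\delta$ preserve $\mathbb W$. The operator $\cL_{\mathbb W}$ is built from derivatives, smooth multiplications, $P$ and $\vec P$. Therefore the commutators $[\Gamma_i^\delta,\cL_{\mathbb W}]$ are bounded, uniformly in $\delta$, from $H^1_0$ to $H^{-1}$ and from $\sH^2_m$ to $\sH^0_m$.

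(i) Let $s=m=0$. G\aa rding's inequality applied to $\Gamma_i^\delta Y$ gives $\Gamma_iY\in H^1$. Hence $Y\in H^2_{\rm loc}$ and $\partial_\theta Y\in H^1$. Near $\partial\D$ we use polar components, and we regard $Y$ as a function of $r$ with values in $QL^2(\mathbb S^1)\times\R^3$, or in $QL^2(\mathbb S^1)\times\R$ when $\mathbb W=\mathbb V_0$. Then $\cL_{\mathbb W}Y=-\partial_r(\mathsf A(r)\partial_rY)$ plus terms with at most one radial derivative. The operator $\mathsf A(r)$ corresponds to the quadratic form
\[
P\big[a^{rr}(\dot\Psi-\chi-\zeta\,\partial_r\Psi)^2\big]+\rho^2H''(\rho)\zeta^2+\frac{\big(\dot A-I\zeta P(R^{-2})-IP(\chi\,b^r_{R^{-2}})\big)^2}{P(R^{-2})},
\]
which is positive definite. Up to a smooth operator of finite rank, $\mathsf A(r)$ is the multiplication by $a^{rr}>0$. We can thus solve for $\partial_r^2Y$, and we obtain $Y\in H^2$.

Applying the estimate of order $m$ to $\Gamma_i^\delta Y$ gives the estimate of order $m+1$. This settles the case $s=0$. For $s\ge1$, we have $\sH^s_m\subset\sH^0_{m+s}$, hence $Y\in\sH^2_{m+s}$. The formula for $\partial_r^2Y$ then exchanges one conormal derivative for one normal derivative, $s$ times.

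(ii) Existence and uniqueness follow from Lemma \ref{Gard} and the Lax--Milgram theorem. Let $m=0$. By Lemma \ref{Gard} and (i), there is $Y_1\in\mathbb V_0$ with $\|Y_1\|_{H^2}\le C\|f\|$ which solves the equations for the components $(\chi,\zeta)$. The difference $Y-Y_1$ has the same $\dot u$. Its source is bounded by $C\|f\|$ and acts only on $\dot u$. We test with the complex conjugate of $Y-Y_1$. Since $\mathfrak a$ is real and $\mathfrak a+z_1\|\dot u\|^2\ge0$, we get $|z|\,\|\dot u\|^2\le C\|f\|\,\|\dot u\|$. Then (i) gives the bound in $H^2$. The case $m+1$ follows from the case $m$ applied to $\Gamma_i^\delta Y$, because the additional term $z[\Gamma_i^\delta,\M^{-1}]\dot u$ is bounded by $C|z|\,\|\dot u\|_{0,m}$.
\end{proof}

\begin{pro}\label{Field}
Let $s\in\{0,1,2\}$. For $u$ near $0$ in $\sU_0^{s+2}$, the system \eqref{static} has a unique solution $(\eta,\rho,I)$ near $(0,\rho_0,I_0)$. It depends smoothly on $u$, and
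\[
\cN(u)=-\M\begin{pmatrix}F\\G\end{pmatrix}
\]
is smooth with values in $\sU^s$. The operator $\cN'(0)$, with domain $\sU^2_0$, generates an analytic semigroup on $\sU^0$. For large real $z$, the operator $z-\cN'(0)$ is an isomorphism from $\sU_0^{s+2}$ onto $\sU^s$.
\end{pro}

\begin{proof}
We show that the derivative of $\cS$ in $(\eta,\rho,I)$ is invertible. It is injective by \eqref{weakS} and Lemma \ref{Gard}. Let $(f_1,f_2,f_3)$ be given in the target space of Lemma \ref{Smooth}.

Let $c$ be the mean value of $f_1/\rho$ over $\D$. Let $\zeta$ be the radial field with $\Div\zeta=f_1/\rho-c$, which vanishes on $\partial\D$. The function $\eta=y\cdot\zeta$ satisfies $\nabla\eta=y\Div\zeta\in\sH^{s+1}$. With this $\eta$ and with $\dot\rho=c\rho$, we get $\dot\cS_1=f_1$. A suitable choice of $\dot I$ then gives $\dot\cS_2=f_2$. By linearity we may therefore assume that $f_1=f_2=0$.

On $\mathbb V_0$, we have
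\[
\int f_3\,\underline\phi=-\int Qf_3\;\underline\chi+(Pf_3)\nabla\Psi\cdot\underline\zeta ,
\]
and both densities belong to $\sH^s$. Lemmas \ref{Gard} and \ref{Ell} provide $Y\in\mathbb V_0\cap\sH^{s+2}$ such that $\int(\dot\cS_3-f_3)\underline\phi=0$ for all $\underline Y\in\mathbb V_0$. Every smooth function with compact support in $\D\setminus\{0\}$ is of the form $\underline\phi$. Hence $\dot\cS_3=f_3$. The implicit function theorem and Lemma \ref{Smooth} now give the first two assertions.

For $\dot u\in\sU_0^{s+2}$, let $Y$ be the solution of the linearized static system, and set $\mathcal A\dot u=\M(\cL Y)_{\dot u}$. The other components of $\cL Y$ vanish, by \eqref{weakS}. Lemma \ref{Ell}(ii) therefore gives $\|(z+\mathcal A)^{-1}\|\le C/|z|$ on $\sU^0$ in a half-plane, with domain $\sU^2_0$. We have
\[
\cN'(0)\dot u=-\M\begin{pmatrix}\dot F\\\dot G\end{pmatrix}-\dot\M\begin{pmatrix}F\\G\end{pmatrix}.
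\]
The last term belongs to $\sH^{s+1}$, by Lemma \ref{Smooth} and because $G$ is the product of $y$ by a smooth function. With \eqref{principal}, we see that $\mathcal B=\cN'(0)+\mathcal A$ is bounded from $\sU_0^{s+2}$ to $\sU^{s+1}$.

In particular $\mathcal B$ is compact from $\sU^2_0$ to $\sU^0$. Hence $\|\mathcal B\dot u\|_{\sU^0}\le\delta\|\dot u\|_{\sU^2}+C_\delta\|\dot u\|_{\sU^0}$ for every $\delta>0$, and $\cN'(0)$ generates an analytic semigroup. This also gives the isomorphism for $s=0$. The cases $s=1$ and $s=2$ follow successively from Lemma \ref{Ell}(i) and the smoothing property of $\mathcal B$.
\end{proof}

By local uniqueness, the maps constructed for the different values of $s$ coincide near $0$.

\section{Regular solutions for the limit model}\label{Exist}

We use the following maximal regularity theorem \cite[Theorem 4.3.1]{Lun}. Let $\mathsf L$ generate an analytic semigroup on a Banach space $X_0$, with domain $X_1$, and let $0<\beta<1$. Assume that $f\in C^\beta([0,T];X_0)$, $q_0\in X_1$ and $\mathsf Lq_0+f(0)\in(X_0,X_1)_{\beta,\infty}$. Then the solution of $q'=\mathsf Lq+f$, $q(0)=q_0$, belongs to $C^\beta([0,T];X_1)\cap C^{1+\beta}([0,T];X_0)$. Its norm is bounded by the norms of these three data, uniformly for $T\le1$.

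\begin{proof}[Proof of Theorem \ref{ThmEx}]
We take $X_0=\sU^0$, $X_1=\sU^2_0$, $\mathsf L=\cN'(0)$ and $\beta=1/4$.

\emph{Step 1. The initial data.} The function $q_0=\cN(0)$ is smooth. It vanishes on $\partial\D$, because $h'(0)=g'(0)=0$. Thus $q_0\in\sU_0^4$ and $f=\mathsf Lq_0\in\sU^2$. Let $f_\delta$ be obtained from $f$ by a smooth cut-off in the layer $r_0-r<\delta$. Since $f$ is radial and belongs to $\sH^2$, we have
\[
\|f-f_\delta\|_{X_0}\le C\delta^{1/2},\qquad \|f_\delta\|_{X_1}\le C\delta^{-3/2}.
\]
Therefore $\mathsf Lq_0\in(X_0,X_1)_{1/4,\infty}$.

\emph{Step 2. Existence.} For a parameter $c$ close to $1$, we consider the problem
\begin{equation}\label{qeq}
q'=c\,\cN'\Big(c\int_0^tq\Big)q,\qquad q(0)=q_0 .
\end{equation}
We write it as $q'=\mathsf Lq+f[q]$. We work in the set of $q\in C^\beta([0,T];X_1)$ with $q(0)=q_0$ and with norm at most $M$. On this set, $\int_0^tq$ has norm $O(MT^{1-\beta})$ in $C^\beta([0,T];X_1)$. Hence the norm and the Lipschitz constant of $q\mapsto f[q]\in C^\beta([0,T];X_0)$ are $O_M(T^{1-\beta}+|c-1|)$. Moreover $\mathsf Lq_0+f[q](0)=c\,\mathsf Lq_0$.

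We choose $M$ large, and then $T$ and $|c-1|$ small. The maximal regularity theorem gives a contraction, whose fixed point $q_c$ depends smoothly on $c$. We set $q=q_1$ and $u=\int_0^tq$. The difference $u'-\cN(u)$ has zero derivative and vanishes at $t=0$. Hence $u'=\cN(u)$, which is \eqref{grad}.

\emph{Step 3. Regularity in time.} We use the parameter trick of \cite{Ang}. By uniqueness, $q_c(t)=q(ct)$ for $c\le1$. Differentiating in $c$, we find that $tq'(t)$ belongs to $C^\beta([0,T];X_1)$ and vanishes at $t=0$. With $\ell(t)=t^{-3/4}$, this gives
\[
u\in C^1([0,T];\sU^2_0),\qquad \|u''(t)\|_{\sH^2}\le C\ell(t).
\]

\emph{Step 4. Regularity in space.} For large $z$, the map $u\mapsto zu-\cN(u)$ is a local diffeomorphism near $0$, both from $\sU^2_0$ to $\sU^0$ and from $\sU_0^4$ to $\sU^2$. Along the solution it takes the value $zu-u'$. This function is continuous with values in $\sU^2$, and its time derivative is bounded there by $C\ell$. After decreasing $T$, we obtain
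\[
u\in C([0,T];\sU^4_0),\qquad \|u'(t)\|_{\sH^4}\le C\ell(t).
\]
Proposition \ref{Field}, with $s=0$ and $s=2$, now gives
\begin{gather*}
\|\xi\|_{\sX^4}+\|\partial_t\xi\|_{\sX^2}+\|(\rho,I)\|_{\sH^3}+\|\partial_t(\rho,I)\|_{\sH^1}\le C,\\
\|\partial_t\xi\|_{\sX^4}+\|\partial_t^2\xi\|_{\sX^2}+\|\partial_t(\rho,I)\|_{\sH^3}+\|\partial_t^2(\rho,I)\|_{\sH^1}\le C\ell .
\end{gather*}
Furthermore $\M^{-1}$ is bounded in $\sX^3\subset C^2$, so that $(F,G)=-\M^{-1}u'$ is bounded by $C\ell$ in $C^2$. By \eqref{pF} and $G=-\nabla I$, we deduce that $\|(\rho,I)\|_{C^3}\le C\ell$.

\emph{Step 5. Conclusion.} By Lemma \ref{Calc}(i) and the choice $N=30$, these bounds imply all the hypotheses of Proposition \ref{Mult}. We thus obtain a regular solution. It is nested by construction, and it is stable for small $T$ by Lemma \ref{Coer}(i). Any other regular solution with the same initial state is a weak solution with $\eps=\mu=0$, by Proposition \ref{Bal}. Theorem \ref{ThmConv} then gives $\cD=0$, which is the uniqueness.
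\end{proof}

\end{document}
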